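\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\wh}{\widehat}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\HS}{\mathrm{HS}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}
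\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\allowdisplaybreaks

\title{Particle Decomposition and Plancherel Formula\\ for Quantum Affine Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the tensor product of an integrable highest weight module and an integrable lowest weight module of the opposite level over an untwisted quantum affine algebra with $0<q<1$. We prove that its Hilbert completion is a direct integral of tensor products of fundamental modules with spectral parameters on the unit circle. The multiplicities are numbers of restricted paths, and the measure is a product of scalar factors of $R$-matrices. This establishes, in all untwisted types and at all levels, the particle decomposition of the space of states conjectured by Davies, Foda, Jimbo, Miwa and Nakayashiki for the XXZ chain. In a limit we obtain a Plancherel formula for Lusztig's inner product on the modified quantum affine algebra at level zero.
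\end{abstract}

\section{Introduction}\label{sec:int}

The quantum affine algebra $U_q(\wh\g)$ enters the theory of solvable lattice models through two of its presentations. The $R$-matrix presentation encodes the Boltzmann weights, while the Drinfeld presentation~\cite{d:nr,b:bg} governs the finite-dimensional modules. The two were identified by Ding and Frenkel~\cite{df:it} in type $A$ and by Jing, Liu and Molev in the other classical types; see~\cite{jlm:ib}. Both are used below to answer a basic question about these models, that of the completeness of their particle states.

Davies, Foda, Jimbo, Miwa and Nakayashiki~\cite{dfjmn} proposed that the space of states of the antiferromagnetic XXZ chain is built from completed tensor products $V(\La)\ot V(-\La')$ of highest and lowest weight modules over $U_q(\wh{\sll}_2)$ of levels $1$ and $-1$. They conjectured that this space is the sum over $m\geqslant0$ of direct integrals of the modules $\CC^2(z_1)\ot\dots\ot\CC^2(z_m)$ with $|z_a|=1$. These are the states of $m$ particles of spin $1/2$ in the sense of Faddeev and Takhtajan~\cite{ft:ws}. The conjecture is the hypothesis behind the form factor expansions in the book by Jimbo and Miwa~\cite{jm:aa}. The same picture was developed for higher levels in~\cite{itijmn}, where the multiplicities are counted by restricted paths as predicted by Reshetikhin~\cite{r:sm}, for type $A$ in~\cite{do:ce}, and for types $B$ and $D$ in~\cite{do:es}.

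The closest earlier results concern the limit $q=0$ or the uncompleted tensor product. The crystal form of the decomposition is due to Nakayashiki and Yamada~\cite{ny:cs} for $\sll_2$ and, in terms of extremal weight crystals, to Kashiwara~\cite{k:cb,k:lz} and Beck and Nakajima~\cite{bn:cb} in general. For $\sll_2$ at level one, Feigin, Jimbo, Kashiwara, Miwa, Mukhin and Takeyama~\cite{fjkmmt} described a filtration of the tensor product by extremal weight modules. These results do not determine which spectral parameters occur in the Hilbert completion, and they do not exclude a summand with infinitely many particles. As far as we know, the conjecture has remained open even for the XXZ chain.

We prove it for all untwisted types, all levels and all $0<q<1$. (The convention of~\cite{dfjmn,jm:aa} differs from ours by the sign of $q$.) The theorem is a statement about representations. We do not discuss the passage from finite chains to the space of states.

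Let $\g$ be a simple Lie algebra with simple roots $\al_1,\dots,\al_n$, fundamental weights $\varpi_1,\dots,\varpi_n$ and weight lattice $P$. Long roots have squared length $2$. Let $\wh\g$ be the untwisted affine algebra with the additional simple root $\al_0$. Fix a real number $0<q<1$ and put $r_i=(\al_i,\al_i)/2$ and $q_i=q^{r_i}$. The affine weight $\rho$ satisfies $(\rho,\al_i)=r_i$, and for any weight $\La$ we write $\La_i=(\La,\al_i)/r_i$. The algebra $U=U_q(\wh\g)$ is generated over $\CC$ by the Chevalley generators $e_i$, $f_i$, $k_i^{\pm1}$ with $i=0,\dots,n$. We use the coproduct and the conjugate-linear anti-involution
\begin{gather*}
\Delta(e_i)=e_i\ot k_i^{-1}+1\ot e_i,\qquad \Delta(f_i)=f_i\ot1+k_i\ot f_i,\qquad \Delta(k_i)=k_i\ot k_i,\\
e_i^*=q_i^{-1}k_i^{-1}f_i,\qquad f_i^*=q_i^{-1}k_ie_i,\qquad k_i^*=k_i.
\end{gather*}
A module is {\em unitary} if it has a positive definite inner product with $(Xx,y)=(x,X^*y)$. Inner products are linear in the second argument. Tensor products of unitary modules are unitary.

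Let $\La$ and $\La'$ be dominant integral affine weights of the same level, and put $\mu=\La-\La'\in P$. The simple highest weight module $V(\La)$ and the simple lowest weight module $V(-\La')$ are unitary, with generating unit vectors $v_\La$ and $v_{-\La'}$. Set
\begin{gather*}
\Vc=V(\La)\ot V(-\La'),\qquad v=v_\La\ot v_{-\La'},
\end{gather*}
and let $\Hc$ be the Hilbert completion of $\Vc$. We will also need the principally specialized characters
\begin{gather*}
\chi_\La=\sum_\be q^{2(\rho,\be)}\dim V(\La)_{\La-\be},\qquad
\chi=\prod_{\be>0}\big(1-q^{2(\rho,\be)}\big)^{-\operatorname{mult}\be},
\end{gather*}
where the product is over the positive roots of $\wh\g$. They satisfy $\chi_\La\leqslant\chi<\infty$.

Let $W_i$ be the fundamental $U$-module with top weight $\varpi_i$, normalized as in Section~\ref{subsec:fd}, and let $B_i$ be its crystal. Multiplying the actions of $e_0$ and $f_0$ by $z$ and $z^{-1}$ gives the module $W_i(z)$, which is unitary for $|z|=1$. Write a dominant weight $\la\in P$ as $\varpi_{i_1}+\dots+\varpi_{i_m}$ with $i_1\leqslant\dots\leqslant i_m$, and set
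\begin{gather*}
W(\la;z)=W_{i_1}(z_1)\ot\dots\ot W_{i_m}(z_m),\qquad
\TT_\la=\{z\in\CC^m : |z_1|=\dots=|z_m|=1\}.
\end{gather*}
Let $w_\la$ be the product of the unit top vectors. The group $\Sym_\la=\Sym_{\la_1}\times\dots\times\Sym_{\la_n}$ permutes the variables $z_a$ with equal $i_a$. For $z\in\TT_\la$ the module $W(\la;z)$ is simple, and for $\pi\in\Sym_\la$ the normalized $R$-matrices give a unitary isomorphism $\check R_\pi\colon W(\la;z)\to W(\la;\pi z)$ fixing $w_\la$.

Let $[\tilde B_{ij}(q)]$ be the inverse of the $n\times n$ matrix with the entries $[(\al_i,\al_j)]_q$, where $[a]_q=(q^a-q^{-a})/(q-q^{-1})$. The scalar factors of the $R$-matrices are the series
\begin{gather}\label{gij}
g_{ij}(u)=\exp\sum_{k=1}^\infty c_{ij}\big(q^k\big)\frac{u^k}{k},\qquad
c_{ij}(q)=\frac{\big(q_i^{-1}-q_i\big)\big(q_j^{-1}-q_j\big)}{q^{-1}-q}\,\tilde B_{ij}(q).
\end{gather}
For instance, in types $B$ and $D$ the series $g_{11}(u)$ equals $g(u)/g(0)$ for the function $g(u)$ of~\cite{jlm:ib}. The function $(1-u)^{\delta_{ij}}g_{ij}(u)$ is holomorphic and nonzero near the closed unit disc. Denote by $\gamma_i$ its value at $u=1$ for $j=i$, and introduce the measure
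\begin{gather}\label{sigma}
d\sigma_\la(z)=\frac{q^{(\la,\la)}}{\la_1!\cdots\la_n!}\,\prod_{a=1}^m\gamma_{i_a}^{-1}\prod_{a\ne b}g_{i_ai_b}(z_a/z_b)^{-1}\,dz,
\end{gather}
where $dz$ is the Haar probability measure on $\TT_\la$.

The module $\Vc$ is generated by $v$. A homomorphism $\Phi_x\colon\Vc\to W(\la;z)$ with $\Phi_x(v)=x$ exists exactly when $x$ belongs to the space
\begin{gather*}
M_\la(z)=\big\{x\in W(\la;z)_\mu : f_i^{\La_i+1}x=0\ \text{for}\ i=0,\dots,n\big\};
\end{gather*}
see~\cite[Section~23.3]{l:iq}. We equip this space with the inner product
\begin{gather}\label{form}
\langle x,x'\rangle=\sum_y q^{2(\La+\rho,\be_y)}\big(\Phi_x(v_\La\ot y),\Phi_{x'}(v_\La\ot y)\big),
\end{gather}
where $y$ runs over an orthonormal basis of $V(-\La')$ consisting of vectors of weights $-\La'+\be_y$. Let $\Lc_\la$ be the Hilbert space of measurable families of linear maps $A(z)\colon M_\la(z)\to W(\la;z)$ such that
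\begin{gather*}
A(\pi z)\check R_\pi=\check R_\pi A(z)\quad\text{for}\quad\pi\in\Sym_\la,\qquad
\|A\|^2=\int_{\TT_\la}\|A(z)\|_{\HS}^2\,d\sigma_\la(z)<\infty.
\end{gather*}
The Hilbert--Schmidt norm is taken with respect to~\eqref{form}. Thus $\Lc_\la$ is the direct integral of the modules $W(\la;z)\ot M_\la(z)^*$ over $\TT_\la/\Sym_\la$. A vector $y\in\Vc$ defines the family $\wh y_\la(z)\colon x\mapsto\Phi_x(y)$.

\begin{mthm}
The series~\eqref{form} converges. For $z\in\TT_\la$ the dimension of $M_\la(z)$ is the number of elements $b\in B_{i_1}\ot\dots\ot B_{i_m}$ of weight $\mu$ with $\varphi_i(b)\leqslant\La_i$ for $i=0,\dots,n$. The map
\begin{gather*}
y\mapsto\big(\chi_\La\,q^{(\mu,\mu)}\big)^{-1/2}\,(\wh y_\la)_\la
\end{gather*}
extends to a unitary isomorphism of representations $\Hc\to\bigoplus_\la\Lc_\la$, where the Hilbert sum is over all dominant $\la\in P$.
\end{mthm}

Here $\varphi_i(b)$ is the number of times the Kashiwara operator $\tilde f_i$ can be applied to $b$. Reading $b$ factor by factor turns it into a path of dominant weights from $\La'$ to $\La$. For $\sll_2$ this gives the conjectured decomposition.

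\begin{cor}\label{cor:xxz}
Let $\g=\sll_2$ and let $\La$, $\La'$ have level $\ell$. Then
\begin{gather*}
\Hc\cong\bigoplus_{m\geqslant0}\ \int^{\oplus}_{\TT^m/\Sym_m}\CC^2(z_1)\ot\dots\ot\CC^2(z_m)\ot\CC^{d_m}\,dz,
\end{gather*}
where $d_m$ is the number of paths from $\La'_1$ to $\La_1$ in $\{0,1,\dots,\ell\}$ with $m$ steps $\pm1$. For the XXZ chain $\ell=1$, and $d_m$ equals $1$ or $0$ according to whether $m-\mu_1$ is even or odd.
\end{cor}

As $\La$ and $\La'$ go to infinity with $\mu$ fixed, the norm $\|Xv\|$ tends to the norm $\|X\|_\mu$ of the element $X1_\mu$ of Lusztig's modified algebra. The Main Theorem then becomes a Plancherel formula.

\begin{cor}\label{cor:planch}
For all $X\in U$ and $\mu\in P$ we have
\begin{gather*}
q^{(\mu,\mu)}\|X\|_\mu^2=\frac1\chi\sum_\la\int_{\TT_\la}\big\|X|_{W(\la;z)_\mu}\big\|_{\HS}^2\,d\sigma_\la(z).
\end{gather*}
In particular, the theta function of the weight lattice has the positive expansion
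\begin{gather}\label{theta}
\sum_{\mu\in P}q^{(\mu,\mu)}e^\mu=\frac1\chi\sum_\la\sigma_\la(\TT_\la)\prod_{i=1}^n(\operatorname{ch}W_i)^{\la_i}.
\end{gather}
\end{cor}

The proof of the Main Theorem has three parts. In Section~\ref{sec:compl} we show that $\Hc$ is spanned by subrepresentations with finitely many weights. A symmetry of Lusztig's form produces a trace on bounded intertwiners, and hence a dimension function in the sense of Murray and von Neumann~\cite{mn:ro}. The dimension of the remaining summand obeys a recursive inequality which is incompatible with its Gaussian decay in $\mu$, unless it is zero.

In Section~\ref{sec:norm} we compute the norms of wave packets of extremal vectors. Translations of the affine Weyl group act on the first tensor factor through an ergodic positive map. This reduces the norm to a limit of matrix elements of the universal $R$-matrix, and the measure~\eqref{sigma} comes from its pole at coinciding spectral parameters. In Section~\ref{sec:spec} we show that there are no other extremal vectors, which rules out singular spectrum and spectral parameters off the unit circle.

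\section{Quantum affine algebras}\label{sec:qaa}

Weights of elements of $U$ and of level zero modules are taken modulo the null root, so that they lie in $P$. They are compared by the dominance order of $\g$. The {\em degree} of an element of the affine root lattice is its coefficient of $\al_0$. We let $U_i$ denote the subalgebra generated by $e_i$, $f_i$, $k_i^{\pm1}$, and $U^+$ the subalgebra generated by all $e_i$.

The algebraic facts recalled below hold whenever $q$ is not a root of unity. The forms on $V(\La)$, $V(-\La')$, $W_i$ and $U^+$ are nondegenerate, depend continuously on $q$, and are positive for small $q$ by the theory of crystal bases. They are therefore positive for all $0<q<1$.

\subsection{Inner products and the universal $R$-matrix}\label{subsec:forms}

For a dominant weight $\eta$ let $\Vc^\eta$, $\Hc^\eta$ and $v^\eta$ be the objects attached to the pair $(\La+\eta,\La'+\eta)$. We write $\eta\to\infty$ if $\eta_i\to\infty$ for all $i$. The limit
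\begin{gather*}
\|X\|_\mu=\lim_{\eta\to\infty}\|Xv^\eta\|
\end{gather*}
exists and depends only on $X$ and $\mu$. The corresponding form on the modified algebra is invariant under the anti-automorphism which fixes $e_i$, $f_i$ and inverts $k_i$; see~\cite[Chapter~26]{l:iq} and~\cite[Section~4]{k:cb}. Hence the adjoint of the right multiplication by $e_i$ is the right multiplication by $q_i^{-1}f_ik_i$. On weight $\nu=\mu+\al_i$ this element equals $q^{(\nu,\nu)-(\mu,\mu)}e_i^*$, and there is a similar formula for $f_i$. It follows that
\begin{gather}\label{sym}
q^{(\mu,\mu)}\|X\|_\mu^2=q^{(\nu,\nu)}\|X^*\|_\nu^2\qquad\text{for all $X$ of weight $\nu-\mu$.}
\end{gather}

For $E\in U^+$ and $y\in V(-\La')$ we have $E(v_\La\ot y)=v_\La\ot Ey$. The norm $\|E\|=\|E\|_\mu$ does not depend on $\mu$. Choose an orthonormal basis $\{E_b\}$ of $U^+$ whose elements have weights $\be_b$ in the affine root lattice. If $\partial_i$ and $\partial_i'$ are the adjoints of the left and right multiplications by $e_i$ on $U^+$, then for $E$ of weight $\be$ the commutation rule~\cite[Proposition~3.1.6]{l:iq} reads
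\begin{gather*}
e_i^*E=\partial_iE+q^{-(\al_i,\be)}Ee_i^*-q^{(\al_i,\be-\al_i)}k_i^{-2}\,\partial'_iE.
\end{gather*}
We need two standard consequences of this rule~\cite[Sections~4.1 and~6.1]{l:iq}, written in terms of adjoints. The first is the Casimir identity
\begin{gather}\label{cas}
\sum_bE_b\,q^{\kappa}E_b^*=1\qquad\text{on}\quad V(-\La'),
\end{gather}
where $\kappa$ acts on weight $-\La'+\be$ by $\kappa(\be)=2(\La'+\rho,\be)-(\be,\be)$. Indeed, the left hand side is self-adjoint, commutes with all $e_i^*$ and fixes $v_{-\La'}$. For the weights which occur we have
\begin{gather}\label{kappa}
\kappa(\be)\geqslant2(\rho,\be)\geqslant2\deg\be.
\end{gather}
Keeping only the contribution of $v_{-\La'}$ in~\eqref{cas} gives $\sum_b|(\psi,E_bv_{-\La'})|^2\leqslant\|\psi\|^2$ for all $\psi$, so that
\begin{gather}\label{contr}
\|Ev\|\leqslant\|E\|\qquad\text{for}\quad E\in U^+.
\end{gather}
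The second consequence is that the universal $R$-matrix acts on vectors of level zero weights $\nu_1$ and $\nu_2$ by
\begin{gather}\label{univ}
\Rc(x_1\ot x_2)=\sum_bq^{-(\nu_1,\nu_2-\be_b)}E_bx_1\ot E_b^*x_2.
\end{gather}
Its composition with the flip is a module homomorphism.

\subsection{Drinfeld generators and fundamental modules}\label{subsec:fd}

Let $x^\pm_{i,k}$ be the Drinfeld generators of $U$ of weights $\pm\al_i$, where $i=1,\dots,n$ and $k\in\ZZ$; see~\cite{b:bg}. We take for $W_i$ the fundamental module of Kashiwara~\cite{k:lz} with its polarization~\cite{n:ew}, with the spectral parameter multiplied by a sign so that the nontrivial Drinfeld polynomials of all $W_i$ coincide.

Let $\Ac_\la$ be the algebra of $\Sym_\la$-invariant Laurent polynomials in $z_1,\dots,z_m$. For $X\in U$ of weight zero define $X(z)$ by $Xw_\la=X(z)w_\la$ in $W(\la;z)$. The following results are known.

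\begin{prop}\label{prop:known}\quad
\begin{enumerate}
\item[{\rm(i)}] Tensor products of modules $W_i(z)$ with $|z|=1$ are simple. On $W(\la;z)\ot W(\la;z')$ we have
\begin{gather}\label{rk}
\Rc=q^{-(\la,\la)}K(z,z')\,\overline R(z,z'),\qquad K(z,z')=\prod_{a,b=1}^mg_{i_ai_b}(z_a/z'_b),
\end{gather}
where $\overline R(z,z')$ is rational, fixes $w_\la\ot w_\la$, and is regular if $|z_a|\leqslant|z'_b|$ for all $a,b$. In particular, $\overline R(z,z)$ is the flip for $z\in\TT_\la$.
\item[{\rm(ii)}] The map $X\mapsto X(z)$ is a homomorphism from the weight zero part of $U$ onto $\Ac_\la$. If a vector of weight $\la$ in an integrable module is killed by all $x^+_{i,k}$, then it is killed by the kernel of this map, and all weights of the submodule it generates are $\leqslant\la$.
\item[{\rm(iii)}] For $z\in\TT_\la$ the module $W(\la;z)$ has a weight basis indexed by $B_{i_1}\ot\dots\ot B_{i_m}$ such that the image of $e_i^k$ is spanned by the basis vectors with $\varphi_i(b)\geqslant k$.
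\end{enumerate}
\end{prop}

For the simplicity and the location of the poles in (i) see~\cite{fm:cq,c:bg} and~\cite[Section~9]{k:lz}. The scalar factor is the value on the top vectors of the imaginary root factor of the universal $R$-matrix~\cite{kt:ur,d:rm}, which is displayed in our notation in~\cite[Section~5]{jlm:ib}. For (ii) see~\cite{cp:wm,bn:cb}. The basis in (iii) is the specialization of the global basis of $U\big[z_1^{\pm1},\dots,z_m^{\pm1}\big]w_\la$ constructed in~\cite[Section~8]{k:lz}.

The space $M_\la(z)$ is the orthogonal complement in weight $\mu$ to the images of the operators $e_i^{\La_i+1}$. So part (iii) gives the dimension formula in the Main Theorem.

\begin{lem}\label{lem:fg}
Let $y$ be a vector of dominant weight $\mu\in P$ in an integrable module. If $x^+_{i,k}y=0$ for $-1\leqslant k\leqslant\mu_i$, then $x^+_{i,k}y=0$ for all $k\in\ZZ$.
\end{lem}

\begin{proof}
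Omit the index $i$ and put $l=\mu_i+1$. The elements $x^+_{-1}$ and $x^-_1$ generate a copy of $U_{q_i}(\sll_2)$ which acts locally finitely, so $(x_1^-)^ly=0$. Let $\sum_kp_ku^k$ be the series in the Cartan currents whose eigenvalues on highest vectors are the Drinfeld polynomials. By~\cite[Section~3]{cp:qa}, the product $(x_0^+)^l(x_1^-)^l$ is an invertible multiple of $p_l$ modulo monomials ending with some $x^+_k$, $k\geqslant0$. Such a monomial has total degree $l$ and contains a factor $x^-_j$ with $j\geqslant1$, so $k<l$. Hence $p_ly=0$. The defining relations give
\begin{gather*}
x_0^+p_l=\sum_{j=0}^l[j+1]_{q_i}\,p_{l-j}\,x_j^+,
\end{gather*}
up to a rescaling of $u$, and so $x_l^+y=0$. By the shift automorphism $x^\pm_k\mapsto x^\pm_{k\pm1}$, if any $l+1$ consecutive modes kill $y$, then so does the next one. The symmetry $x^\pm_k\mapsto x^\pm_{-k}$, $q\mapsto q^{-1}$ gives the same for the preceding one.
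\end{proof}

The inverse of the matrix $c(q)=[c_{ij}(q)]$ in~\eqref{gij} has the entries
\begin{gather*}
\frac{q^{-(\al_i,\al_j)}-q^{(\al_i,\al_j)}}{\big(q_i^{-1}-q_i\big)\big(q_j^{-1}-q_j\big)}.
\end{gather*}
Therefore $c(q^k)$ and $c(q^k)^{-1}$ tend to the identity matrix exponentially fast as $k\to\infty$. These matrices are positive definite, since the matrix $\big[[(\al_i,\al_j)]_q\big]$ is nondegenerate for $q>0$ and positive at $q=1$. We can thus write
\begin{gather}\label{kcg}
K(z,z')=C(z,z')\,G(z,z'),\qquad C(z,z')=\prod_{i_a=i_b}(1-z_a/z'_b)^{-1},
\end{gather}
where $G$ is holomorphic and nonzero near the region $|z_a|\leqslant|z'_b|$. In terms of the Weyl measure
\begin{gather*}
dh=\frac1{\la_1!\cdots\la_n!}\prod_{a\ne b,\ i_a=i_b}(1-z_a/z_b)\,dz
\end{gather*}
formula~\eqref{sigma} becomes
\begin{gather}\label{sigmah}
d\sigma_\la=q^{(\la,\la)}G(z,z)^{-1}dh.
\end{gather}
The products $s_\tau$ of rational Schur functions in the $n$ groups of variables form an orthonormal basis of $\Ac_\la$ with respect to $dh$. The Cauchy identity reads $C(z,z')=\sum s_\tau(z)s_\tau(1/z')$, summed over the polynomial $s_\tau$.

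\subsection{Hilbert completions}\label{subsec:hilb}

The space $\Hc$ is contained in the $U$-module
\begin{gather*}
\wh\Vc=\prod_{\be,\be'}V(\La)_{\La-\be}\ot V(-\La')_{-\La'+\be'},
\end{gather*}
whose elements are identified with the linear functionals on $\Vc$ by the inner product. An element is {\em homogeneous} if $\be'-\be$ is the same for all its nonzero components. For $\La'=\La$ the invariants in $\wh\Vc$ are spanned by the canonical element
\begin{gather}\label{omega}
\Omega_\La=\sum_yq^{(\rho,\be_y)}\,y\ot\bar y=v+\cdots,\qquad\|\Omega_\La\|^2=\chi_\La.
\end{gather}
Here $y$ runs over an orthonormal basis of $V(\La)$ with weights $\La-\be_y$, and the vectors $\bar y$ form a suitable orthonormal basis of $V(-\La)$.

For each $i$ the module $\Vc$ is an orthogonal sum of finite-dimensional $U_i$-modules. So $\Hc$ is the Hilbert sum of its $U_i$-isotypic components, and $U_i$ acts on each of them by bounded operators. An {\em intertwiner} between two such spaces is a bounded operator which, for every $i$, respects the isotypic components and commutes with $U_i$ on them. Equivalently, it restricts to a homomorphism $\Vc_1\to\wh\Vc_2$. Intertwiners are closed under products, adjoints, weak limits and polar decomposition. A closed subspace is {\em invariant} if the projection onto it is an intertwiner. The closure of any submodule of $\Vc$ is invariant.

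For dominant $\la\in P$ let $\Hc^{\leqslant\la}$ be the orthogonal complement to the submodule generated by the weight spaces $\Vc_\nu$ with $\nu\not\leqslant\la$. Its set of weights is stable under the Weyl group and is therefore finite. Hence $U$ acts on $\Hc^{\leqslant\la}$ by bounded operators. Let $\Kc_\la$ be its subspace of weight $\la$, and let $\Hc_\la$ be the closure of $U\Kc_\la$.

If $\la'\not\leqslant\la$, then $\Kc_{\la'}$ is orthogonal to $\Hc^{\leqslant\la}$, so the subspaces $\Hc_\la$ are mutually orthogonal. If $\la'$ is a maximal weight of an invariant subspace with finitely many weights, then the corresponding weight vectors lie in $\Kc_{\la'}$ by Proposition~\ref{prop:known}(ii). It follows that $\Hc^{\leqslant\la}=\bigoplus_{\la'\leqslant\la}\Hc_{\la'}$. We define $\Hc^\infty$ by the orthogonal decomposition
\begin{gather}\label{decomp}
\Hc=\Hc^\infty\oplus\bigoplus_\la\Hc_\la,
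\end{gather}
and denote the projections by $P^\infty$ and $P_\la$. Intertwiners and their adjoints preserve the spaces $\Hc^{\leqslant\la}$, so they commute with these projections.

\section{Completeness}\label{sec:compl}

The goal of this section is to prove that $\Hc^\infty=0$. We will work with all pairs $(\La,\La')$ of dominant weights of equal levels at once. Objects attached to different pairs are distinguished by superscripts in parentheses.

\subsection{Bounded intertwiners}

\begin{lem}\label{lem:bdd}\quad
\begin{enumerate}
\item[{\rm(i)}] There is an intertwiner $C_\eta\colon\Hc^\eta\to\Hc$ with $C_\eta v^\eta=v$ and $\|C_\eta\|^2\leqslant\chi$.
\item[{\rm(ii)}] For any $y\in\Vc_\nu$ there are a pair with $\mu^{(1)}=\nu$ and an intertwiner $\Hc^{(1)}\to\Hc$ taking $v^{(1)}$ to~$y$.
\end{enumerate}
\end{lem}

\begin{proof}
Pairing the two middle factors with $\Omega_\eta$ gives a homomorphism
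\begin{gather}\label{contract}
V(\La)\ot V(\eta)\ot V(-\eta)\ot V(-\La')\to\Vc
\end{gather}
of norm $\chi_\eta^{1/2}$. We get $C_\eta$ by composing it with the isometric embeddings of $V(\La+\eta)$ and $V(-\La'-\eta)$ into the first two and the last two factors.

In (ii) take first $y=f_jv\ne0$. If $\eta_j>0$, then $V(\La)\ot V(\eta)$ contains a highest vector $f_jv_\La\ot v_\eta-c\,v_\La\ot f_jv_\eta$. The corresponding embedding of $V(\La+\eta-\al_j)$ is a multiple of an isometry. Using it in place of the embedding of $V(\La+\eta)$, we get an intertwiner which takes the generating vector to $f_jv$. The case $y=e_jv$ is symmetric. Compositions of these maps cover all vectors $Xv$ with $X$ a monomial. Finally, any two pairs with the same difference are dominated by a third one, so part (i) allows us to form linear combinations.
\end{proof}

\subsection{A trace on intertwiners}

\begin{lem}\label{lem:a}
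There is a positive injective intertwiner $A\colon\Hc\to\Hc$ such that
\begin{gather}\label{adef}
(y,Ay)=\sup_{X\in U}\frac{|(y,Xv)|^2}{\|X\|_\mu^2}\qquad\text{for all}\quad y\in\Hc.
\end{gather}
\end{lem}

\begin{proof}
Denote the right hand side by $N(y)^2$. We claim that $\|C_\eta^*y\|\to N(y)$ as $\eta\to\infty$. Since $(y,Xv)=(C_\eta^*y,Xv^\eta)$, we have
\begin{gather*}
N(y)\leqslant\liminf\|C_\eta^*y\|\leqslant\chi^{1/2}\|y\|.
\end{gather*}
So it is enough to prove that $\limsup\|C_\eta^*y\|\leqslant N(y)$ for $y\in\Vc$.

Let $\Vc^\eta_k$ be the sum of the components of $\Vc^\eta$ for which both $\be$ and $\be'$ have height at most~$k$. The vector $C_\eta^*y$ is obtained by inserting $\Omega_\eta$ into $y$ and projecting onto $\Hc^\eta$. The component of $\Omega_\eta$ labelled by $\be$ has squared norm at most $q^{2(\rho,\be)}\dim U^+_\be$, and the sum of these numbers is $\chi$. Hence the distance from $C_\eta^*y$ to $\Vc_k^\eta$ tends to zero as $k\to\infty$, uniformly in $\eta$.

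For large $\eta$ the space $\Vc^\eta_k$ has the basis $FEv^\eta$, where $F$ and $E$ run over fixed bases of the polynomials of height at most $k$ in the $f_i$ and in the $e_i$, respectively. This basis is unitriangular with respect to the basis $Fv_{\La+\eta}\ot Ev_{-\La'-\eta}$, so its Gram matrix has a nondegenerate limit. The inner products $(C_\eta^*y,FEv^\eta)=(y,FEv)$ do not depend on $\eta$. Thus the squared norm of the projection of $C_\eta^*y$ to $\Vc^\eta_k$ converges to the supremum in~\eqref{adef} taken over the span of the elements $FE$. This proves the claim.

We can now take for $A$ the weak limit of $C_\eta C_\eta^*$. It is injective because $Uv$ is dense.
\end{proof}

Taking $X=1$ in~\eqref{adef} gives $|(y,v)|\leqslant\|A^{1/2}y\|$. Therefore $v=A^{1/2}\zeta$ for a vector $\zeta$ with $\|\zeta\|\leqslant1$. For an intertwiner $\theta\colon\Hc\to\Hc$ put
\begin{gather*}
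\operatorname{tr}\theta=q^{(\mu,\mu)}(\zeta,\theta\zeta).
\end{gather*}

\begin{prop}\label{prop:trace}
For any intertwiner $\theta\colon\Hc^{(1)}\to\Hc^{(2)}$ we have $\operatorname{tr}\theta^*\theta=\operatorname{tr}\theta\theta^*$.
\end{prop}

\begin{proof}
Write $\mu$ and $\nu$ for the weights of $v^{(1)}$ and $v^{(2)}$. For $y=\theta v^{(1)}$ the supremum in~\eqref{adef} may be restricted to elements $X$ of weight $\mu-\nu$. We have
\begin{gather*}
\big|\big(\theta v^{(1)},Xv^{(2)}\big)\big|=\big|\big(\theta^*v^{(2)},X^*v^{(1)}\big)\big|,
\end{gather*}
so~\eqref{sym} gives
\begin{gather*}
q^{(\mu,\mu)}\big\|\big(A^{(2)}\big)^{1/2}\theta\big(A^{(1)}\big)^{1/2}\zeta^{(1)}\big\|^2
=q^{(\nu,\nu)}\big\|\big(A^{(1)}\big)^{1/2}\theta^*\big(A^{(2)}\big)^{1/2}\zeta^{(2)}\big\|^2.
\end{gather*}
Replace $\theta$ by $\big(A^{(2)}+\ve\big)^{-1/2}\theta\big(A^{(1)}+\ve\big)^{-1/2}$ and let $\ve\to0$. Since $A$ is injective, the contractions $A^{1/2}(A+\ve)^{-1/2}$ converge strongly to $1$, and the assertion follows.
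\end{proof}

\begin{thm}\label{thm:compl}
The subspace $\Hc^\infty$ in~\eqref{decomp} is zero.
\end{thm}

\begin{proof}
Let $d(\mu)$ be the supremum of $\operatorname{tr}P^\infty$ over all pairs with $\La-\La'=\mu$. Then
\begin{gather}\label{gauss}
d(\mu)\leqslant q^{(\mu,\mu)}.
\end{gather}
Suppose that $y_1,\dots,y_l\in\Vc$ have weights $\nu_1,\dots,\nu_l$ and generate a submodule whose closure contains $\Hc^\infty$. Lemma~\ref{lem:bdd}(ii) provides an intertwiner $\Hc^{(1)}\oplus\dots\oplus\Hc^{(l)}\to\Hc$ taking $v^{(j)}$ to $y_j$. Its product with $P^\infty$ has dense image in $\Hc^\infty$. The partial isometry in the polar decomposition of this product has components $\theta_j$ with $\sum_j\theta_j\theta_j^*=P^\infty$ and $\theta_j^*\theta_j\leqslant P^\infty$. By Proposition~\ref{prop:trace},
\begin{gather}\label{subadd}
\operatorname{tr}P^\infty\leqslant d(\nu_1)+\dots+d(\nu_l).
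\end{gather}

We apply this twice. The vector $f_i^{\mu_i}v$, or $e_i^{-\mu_i}v$ if $\mu_i<0$, generates the same $U_i$-module as $v$. Hence $d(\mu)\leqslant d(s_i\mu)$, and $d$ is invariant under the Weyl group of $\g$. Next let $\mu$ be dominant. By Lemma~\ref{lem:fg}, the vectors $x^+_{i,k}v$ with $1\leqslant i\leqslant n$ and $-1\leqslant k\leqslant\mu_i$ generate a submodule containing all $\Vc_\nu$ with $\nu\not\leqslant\mu$. Its closure contains the orthogonal complement to $\Hc^{\leqslant\mu}$, and hence contains $\Hc^\infty$. So~\eqref{subadd} yields
\begin{gather*}
d(\mu)\leqslant\sum_{i=1}^n(\mu_i+2)\,d(\mu+\al_i).
\end{gather*}
Replace each $\mu+\al_i$ by its dominant conjugate and iterate. At each step the length of the weight grows by at most $\sqrt2$, while its height grows by at least $1$. After $k$ steps the sum of the coefficients is at most $(c_1k)^k$, and all weights have length at least $c_2k$, with positive constants independent of $k$. By~\eqref{gauss},
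\begin{gather*}
d(\mu)\leqslant(c_1k)^k\,q^{c_2^2k^2}\to0.
\end{gather*}
Thus $P^\infty\zeta=0$, whence $P^\infty v=A^{1/2}P^\infty\zeta=0$ and $P^\infty=0$.
\end{proof}

\section{Norms of wave packets}\label{sec:norm}

From now on we fix the pair $(\La,\La')$ and a dominant weight $\la\in P$.

\subsection{Ergodicity of translations}

The operators in the next lemma come from the standard infinite-dimensional representation of the algebra of functions on the quantum group $SU(2)$; see~\cite{w:ts,vs:af}. Let $\ve_0,\ve_1,\dots$ be the standard basis of $\ell^2$, and write $\iota(y)=y\ot\ve_0$. Weights of $U_i$-modules are regarded as integers.

\begin{lem}\label{lem:osc}
To every finite-dimensional unitary $U_i$-module $M$ one can attach a unitary operator $L_M$ on $M\ot\ell^2$, compatibly with all homomorphisms, so that the following holds.
\begin{enumerate}
\item[{\rm(i)}] $L_{M\ot M'}=L_{M'}L_M$.
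\item[{\rm(ii)}] $L_M$ maps $M_l\ot\ve_k$ into the sum of the spaces $M_{2j-l}\ot\ve_{k+j}$.
\item[{\rm(iii)}] If $y\in M_{-l}$ and $f_iy=0$, then $L_M\,\iota(y)=\iota\big(e_i^{(l)}y\big)$, where $e_i^{(l)}$ is the divided power.
\item[{\rm(iv)}] If $M$ is simple and nontrivial, then $T_i=\iota^*L_M\iota$ acts on $M_0$ by a scalar of modulus less than~$1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v_+$ and $v_-=f_iv_+$ be an orthonormal basis of the two-dimensional module. Put $a_k=\big(1-q_i^{2k}\big)^{1/2}$ and define a unitary operator by
\begin{gather*}
L(v_+\ot\ve_k)=a_{k+1}\,v_+\ot\ve_{k+1}-q_i^{k+1}\,v_-\ot\ve_k,\qquad
L(v_-\ot\ve_k)=q_i^k\,v_+\ot\ve_k+a_k\,v_-\ot\ve_{k-1}.
\end{gather*}
Extend it to tensor powers by (i). A direct calculation shows that it fixes the vectors $(v_+\ot v_--q_iv_-\ot v_+)\ot\ve_k$. All homomorphisms between tensor powers are generated by the insertions of this invariant and their adjoints, so they commute with $L$. Hence $L$ extends to direct sums of direct summands of tensor powers, that is, to all $M$.

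Parts (i) and (ii) are clear, and (iii) is checked on $v_-^{\ot l}$. For (iv) take $y=f_i^lv_+^{\ot2l}$ with $l>0$. Its coordinates are nonnegative, and the matrix entries of $L$ displayed above with the output $v_+$ are positive. So $L\iota(y)$ has a nonzero component along $v_+^{\ot2l}\ot\ve_l$, and $\|T_iy\|<\|y\|$.
\end{proof}

Choose a regular dominant element $\xi$ of the coroot lattice. Let $s_{j_l}\cdots s_{j_1}$ be a reduced expression of the translation which acts on level zero weights by $\nu\mapsto\nu+(\xi,\nu)\delta$, where $\delta$ is the null root. It involves all indices $0,\dots,n$. For every dominant $\nu\in P$ and every $k$, the weight $s_{j_{k-1}}\cdots s_{j_1}\nu$ pairs nonpositively with $\al_{j_k}$.

Call a vector $\Psi$ of weight $\la$ {\em extremal} if $U\Psi$ has finitely many weights and all of them are $\leqslant\la$. For such a vector set
\begin{gather*}
S\Psi=e_{j_l}^{(m_l)}\cdots e_{j_1}^{(m_1)}\Psi,\qquad m_k=-\big(s_{j_{k-1}}\cdots s_{j_1}\la\big)_{j_k}.
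\end{gather*}
The factor $e_{j_k}^{(m_k)}$ is applied here to a vector killed by $f_{j_k}$, and $S\Psi$ is again extremal of weight~$\la$. On a tensor product of top vectors $S$ acts factor by factor. Hence in $W(\la;z)$ we have
\begin{gather}\label{sz}
Sw_\la=S(z)w_\la,\qquad S(z)=c\prod_{a=1}^mz_a^{(\xi,\varpi_{i_a})},\qquad|c|=1,
\end{gather}
and all the exponents are positive.

\begin{prop}\label{prop:erg}
Let $\Psi\in\wh\Vc$ be homogeneous and extremal of weight $\la$, and let $p$ be the projection of $V(\La)$ onto $\CC v_\La$. Then the following equality holds in $[0,\infty]$:
\begin{gather*}
\|\Psi\|^2=\chi_\La\lim_{N\to\infty}\frac1N\sum_{t=1}^N\big\|(p\ot1)S^t\Psi\big\|^2.
\end{gather*}
\end{prop}

\begin{proof}
The sums of the affine weight spaces of $V(\La)$ along $\al_i$-strings are finite-dimensional $U_i$-modules $M$. For an operator $Y$ preserving the affine weight spaces, define $\Ec_i(Y)$ on each $M$ by
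\begin{gather*}
\Ec_i(Y)=\iota^*L_M^*(Y\ot1)L_M\,\iota.
\end{gather*}
The map $\Ec_i$ is positive and unital. By Lemma~\ref{lem:osc}(ii) it preserves the class of finite rank operators preserving the weight spaces. Let $Y$ belong to this class.

Decompose $V(-\La')$ into strings $M'$ as well. In a homogeneous vector each $M$ is paired with at most one $M'$, so all sums below are finite. As $L_{M'}$ commutes with $Y$, Lemma~\ref{lem:osc}(i) gives
\begin{gather}\label{heis}
\Ec_i(Y)\ot1=\iota^*L_{M\ot M'}^*(Y\ot1\ot1)L_{M\ot M'}\,\iota.
\end{gather}
Put $\Ec=\Ec_{j_1}\cdots\Ec_{j_l}$. By~\eqref{heis} and Lemma~\ref{lem:osc}(iii),
\begin{gather}\label{evol}
\big\|(p\ot1)S^t\Psi\big\|^2=\big(\Psi,\big(\Ec^t(p)\ot1\big)\Psi\big).
\end{gather}

Now apply~\eqref{heis} for the pair $(\La,\La)$ to the invariant vector $\Omega=\Omega_\La$. We get
\begin{gather*}
(\Ec_i(Y)\ot1)\Omega=T_i^*(Y\ot1)\Omega,
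\end{gather*}
so that $(\Ec^t(p)\ot1)\Omega=T^tv$ with $T=T_{j_1}^*\cdots T_{j_l}^*$. We regard $T$ as a contraction of the Hilbert sum of the components with $\be'=\be$. If $T$ fixes a vector, then each factor preserves its norm. By Lemma~\ref{lem:osc}(iv) the vector is then invariant under every $U_i$, so it is a multiple of $\Omega$. The mean ergodic theorem for contractions shows that the averages of $T^tv$ converge to the projection $\Omega/\chi_\La$ of $v$ onto $\CC\Omega$.

In view of~\eqref{omega}, the operators $Y_N=N^{-1}\sum_{t=1}^N\Ec^t(p)$ converge to the scalar $1/\chi_\La$ on each weight space. Since $0\leqslant Y_N\leqslant1$, the assertion follows from~\eqref{evol}, by dominated convergence if $\|\Psi\|<\infty$ and by Fatou's lemma otherwise.
\end{proof}

\subsection{Estimates from the $R$-matrix}

For $x\in M_\la(z)$ and $y\in V(-\La')$ we abbreviate $x_y=\Phi_x(v_\La\ot y)$. Note that $x_{Ey}=Ex_y$ for $E\in U^+$. Sums over $y$ are taken over the basis used in~\eqref{form}. The recursion in the next proof is a form of the quantum Knizhnik--Zamolodchikov equation~\cite{fr:qa}.

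\begin{lem}\label{lem:growth}
There is a constant $c_0$ such that for all $z\in\TT_\la$, $x\in M_\la(z)$ and $k\geqslant0$ we have
\begin{gather*}
a_k:=\sum_{\deg\be_y=k}\|x_y\|^2\leqslant c_0\,q^{-k}\|x\|^2.
\end{gather*}
In particular, \eqref{form} converges, and $\|x\|^2\leqslant\langle x,x\rangle\leqslant c_0(1-q)^{-1}\|x\|^2$. One constant serves for all pairs $(\La+\eta,\La'+\eta)$ with large $\eta$.
\end{lem}

\begin{proof}
Let $b_k$ be the sum of the squared Hilbert--Schmidt norms on $W(\la;z)$ of the elements $E_b$ of degree $k$. By~\eqref{univ}, the series $\sum b_kr^k$ is a fixed linear combination of matrix entries of $\Rc$ on $W(\la;rz)\ot W(\la;z)$. By Proposition~\ref{prop:known}(i) it is holomorphic for $|r|<1$ and continuous in $z$. So $b_k\leqslant c_1q^{-k}$ uniformly on $\TT_\la$.

For $w\in W(\la;z)$ let $\psi$ be the vector of degree $k$ in $V(-\La')$ such that $(\psi,y)=(w,x_y)$ for all $y$ of degree $k$. Compute $\|\psi\|^2$ by~\eqref{cas} and sum over an orthonormal basis of vectors $w$. With the use of~\eqref{kappa} we obtain
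\begin{gather*}
a_k=\sum_{\deg(\be_b+\be_y)=k}q^{\kappa(\be_y)}\|E_bx_y\|^2\leqslant\sum_{j=0}^kb_{k-j}\,q^{2j}a_j.
\end{gather*}
Thus $q^ka_k\leqslant c_1\Sigma_k$, where $\Sigma_k=\sum_{j\leqslant k}q^{3j}a_j$, and so $\big(1-c_1q^{2k}\big)\Sigma_k\leqslant\Sigma_{k-1}$. Choose $k_0$ with $c_1q^{2k_0}<1$. Then all $\Sigma_k$ are bounded by a constant multiple of $\Sigma_{k_0}$.

Only finitely many $\be_y$ contribute to $\Sigma_{k_0}$, because $\mu+\be_y$ must be a weight of $W(\la;z)$. Hence $\Sigma_{k_0}$ is bounded by a multiple of $\|x\|^2$. This bound is uniform for large $\eta$, since on each weight space of $U^+$ the norms $\|Ev_{-\La'-\eta}\|$ converge to the norm $\|E\|$.
\end{proof}

By a {\em section} we mean a function $x(z)\in W(\la;z)$ on $\TT_\la$ such that $x(\pi z)=\check R_\pi x(z)$ for all $\pi\in\Sym_\la$. It is {\em polynomial} if its coordinates are Laurent polynomials. The algebra $U$ acts on sections, and the function $(w_\la,x(z))$ is $\Sym_\la$-invariant.

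\begin{lem}\label{lem:schur}
Let $x$ be a polynomial section of weight $\nu$ whose exponents are at most $d$ in absolute value. Set
\begin{gather*}
I_t(x)=\sum_b\left|\int_{\TT_\la}S(z)^{-t}\big(w_\la,E_bx(z)\big)\,dh\right|^2.
\end{gather*}
Then
\begin{gather*}
\lim_{t\to\infty}I_t(x)=q^{(\nu,\nu)-(\la,\la)}\int_{\TT_\la}\|x(z)\|^2G(z,z)\,dh.
\end{gather*}
Moreover, $I_t(x)\leqslant c(1+d)^c\int\|x(z)\|^2dz$ for a constant $c$ independent of $t$ and $x$.
\end{lem}

\begin{proof}
For $0<r<1$ and $z,z'\in\TT_\la$ formulas~\eqref{univ}, \eqref{rk} and~\eqref{kcg} give
\begin{gather*}
\sum_br^{\deg\be_b}\big(w_\la,E_bx(z)\big)\overline{\big(w_\la,E_bx(z')\big)}=C(rz,z')\,F_r(z,z'),
\end{gather*}
where
\begin{gather*}
F_r(z,z')=q^{(\nu,\nu)-(\la,\la)}G(rz,z')\big(w_\la\ot x(z'),\overline R(rz,z')\,(x(z)\ot w_\la)\big).
\end{gather*}
The function $F_r$ is $\Sym_\la$-invariant in $z$ and in $z'$, because the left hand side and $C$ are. It is smooth in all variables up to $r=1$. Expand it as
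\begin{gather*}
F_r(z,z')=\sum_{\tau,\tau'}F_r^{\tau\tau'}\,\overline{s_\tau(z)}\,s_{\tau'}(z').
\end{gather*}
The coefficients decrease rapidly, uniformly in $r$. The sum of their absolute values is bounded in terms of finitely many derivatives of $x$, and hence by $c(1+d)^c\int\|x\|^2dz$.

Multiply the first identity by $S(z)^{-t}S(z')^t$, integrate, apply the Cauchy identity and let $r\to1$. We find that $I_t(x)$ is the sum of the coefficients $F_1^{\tau\tau}$ over those $\tau$ for which $S(z)^ts_\tau(z)$ is a polynomial. This proves the estimate. By~\eqref{sz} every $\tau$ is included for large $t$, so the limit equals
\begin{gather*}
\sum_\tau F_1^{\tau\tau}=\int_{\TT_\la}F_1(z,z)\,dh.
\end{gather*}
It remains to recall that $\overline R(z,z)$ is the flip.
\end{proof}

\subsection{The norm formula}

For an integrable section with $x(z)\in M_\la(z)$ define the {\em wave packet} $\Psi[x]\in\wh\Vc$ by
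\begin{gather}\label{packet}
(\Psi[x],y)=\int_{\TT_\la}\big(w_\la,\Phi_{x(z)}(y)\big)\,dh,\qquad y\in\Vc.
\end{gather}
For $X\in U$ the vector $X\Psi[x]$ is given by the same formula with $Xw_\la$ in place of $w_\la$. Hence $\Psi[x]$ is extremal of weight $\la$.

\begin{thm}\label{thm:norm}
If $x$ is square integrable with respect to $dh$, then $\Psi[x]\in\Kc_\la$ and
\begin{gather}\label{norm}
\|\Psi[x]\|^2=\chi_\La\,q^{(\mu,\mu)-(\la,\la)}\int_{\TT_\la}\langle x(z),x(z)\rangle\,G(z,z)\,dh.
\end{gather}
\end{thm}

\begin{proof}
Suppose first that $x$ is polynomial and homogeneous in $z$. Then $\Psi=\Psi[x]$ is homogeneous. Write $(p\ot1)S^t\Psi=v_\La\ot\psi_t$. By~\eqref{sz},
\begin{gather*}
(\psi_t,E_by)=\int_{\TT_\la}S(z)^{-t}\big(w_\la,E_bx_y(z)\big)\,dh,
\end{gather*}
so the Casimir identity~\eqref{cas} gives
\begin{gather*}
\|\psi_t\|^2=\sum_yq^{\kappa(\be_y)}I_t(x_y).
\end{gather*}
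Here $x_y$ is a polynomial section of weight $\mu+\be_y$, and its exponents are bounded by $\deg\be_y$ plus a constant. By~\eqref{kappa} and Lemmas~\ref{lem:growth} and~\ref{lem:schur}, the terms with $\deg\be_y=k$ contribute $O\big((1+k)^cq^k\big)$, uniformly in $t$. We may therefore let $t\to\infty$ term by term. Since
\begin{gather*}
\kappa(\be)+(\mu+\be,\mu+\be)=2(\La+\rho,\be)+(\mu,\mu),
\end{gather*}
the limit of $\chi_\La\|\psi_t\|^2$ is the right hand side of~\eqref{norm}. Proposition~\ref{prop:erg} now proves~\eqref{norm} in this case. Sections of different degrees are orthogonal for both sides, so~\eqref{norm} holds for all polynomial sections.

Finally, these sections are dense. Indeed, $M_\la(z)$ is the kernel of a polynomial matrix of constant rank on $\TT_\la$, so it is spanned by values of polynomial solutions. If $z$ has trivial stabilizer, such a solution can be made to vanish at the other points of the orbit. Symmetrize it by the operators $\check R_\pi$ and multiply by an invariant common denominator without zeros on $\TT_\la$. This shows that polynomial sections span $M_\la(z)$ for almost all $z$. They form a module over $\Ac_\la$, and so they are dense among the square integrable sections. Both~\eqref{packet} and~\eqref{norm} extend by continuity.
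\end{proof}

\section{The spectral measure and the decomposition}\label{sec:spec}

\subsection{Absolute continuity}

By Proposition~\ref{prop:known}(ii), the algebra $\Ac_\la$ acts on $\Kc_\la$ by bounded operators. Since $X^*(z)=\overline{X(z)}$ on $\TT_\la$, taking adjoints corresponds to complex conjugation on $\TT_\la$. So each vector of $\Kc_\la$ has a spectral measure on $(\CC^\times)^m/\Sym_\la$.

\begin{lem}\label{lem:lift}
There is a constant $c$ such that every polynomial $F\in\Ac_\la$ has the form $F=E(z)$ for an element $E\in U^+$ of weight zero with $\|E\|\leqslant c\,\|F\|_{L^2(dh)}$.
\end{lem}

\begin{proof}
The map $E\mapsto E(z)$ is graded, with finite-dimensional graded components. By~\eqref{univ} and~\eqref{rk}, its product with its adjoint is the operator on polynomials with the kernel
\begin{gather*}
\sum_{\be_b\in\ZZ\delta}E_b(z)\overline{E_b(z')}=K(z,z').
\end{gather*}
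We have to show that this operator is bounded below.

Consider the tensor product of $n$ copies of the ring of symmetric functions with the Hall inner product. Let $\Gamma$ be its algebra automorphism which acts on the span of the $n$ power sums of degree $k$ by the matrix $c(q^k)$. It is a positive operator. Restriction to the variables $z$ is the orthogonal projection $\Pi$ onto the span of the products of Schur functions with at most $\la_1,\dots,\la_n$ rows. By~\eqref{gij}, the operator $\Pi\Gamma\Pi$ has the kernel $K$.

The kernel of $\Pi\Gamma^{-1}\Pi$ is obtained by replacing $c(q^k)$ with $c(q^k)^{-1}$. So it has the form $C(z,z')G'(z,z')$, where $G'$ is holomorphic near the region $|z_a|\leqslant|z'_b|$. We can expand $G'=\sum_jA_j(z)\overline{A'_j(z')}$ with invariant polynomials satisfying $\sum_j\sup|A_j|\sup|A'_j|<\infty$. As $C$ is the kernel of the identity, $\Pi\Gamma^{-1}\Pi$ is the sum of the products of the multiplication by $A_j$ and the adjoint of the multiplication by $A'_j$. Hence it is bounded. The inequality $\|F\|^4\leqslant(F,\Gamma F)\big(F,\Gamma^{-1}F\big)$ now gives the required lower bound.
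\end{proof}

\begin{prop}\label{prop:ac}
The spectral measure of any vector of $\Kc_\la$ is supported on $\TT_\la/\Sym_\la$ and is absolutely continuous with respect to $dh$.
\end{prop}

\begin{proof}
Suppose first that $\mu=\la$, so that $P_\la v\in\Kc_\la$. For $F$ and $E$ as in Lemma~\ref{lem:lift}, inequality~\eqref{contr} gives
\begin{gather*}
\|FP_\la v\|=\|P_\la Ev\|\leqslant\|E\|\leqslant c\,\|F\|_{L^2(dh)}.
\end{gather*}
The element $z_1\cdots z_m$ acts unitarily on both sides, so the estimate holds for all $F\in\Ac_\la$. Thus $F\mapsto FP_\la v$ extends to a bounded $\Ac_\la$-linear map from $L^2(\TT_\la/\Sym_\la,dh)$. By polar decomposition, the cyclic subspace of $P_\la v$ is equivalent to an invariant subspace of this $L^2$ space. This proves the assertion for $P_\la v$.

In general, the vectors with the required property form a closed subspace of $\Kc_\la$, and intertwiners preserve this property. By Lemma~\ref{lem:bdd}(ii), the subspace contains $P_\la y$ for all $y\in\Vc_\la$. These vectors are dense in $\Kc_\la$.
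\end{proof}

\begin{cor}\label{cor:all}
Every vector $\Psi\in\Kc_\la$ is the wave packet of a square integrable section.
\end{cor}

\begin{proof}
Let $\varrho(z)\,dh$ be the spectral measure of $\Psi$. For $X,X'\in U$ we have
\begin{gather*}
(X\Psi,X'\Psi)=\int_{\TT_\la}(Xw_\la,X'w_\la)\,\varrho\,dh.
\end{gather*}
So $X\Psi\mapsto Xw_\la$ extends to an isometric homomorphism from the closure of $U\Psi$ to the space of sections which are square integrable for $\varrho\,dh$. Project $v$ onto this closure and let $x$ be the corresponding section. The relations satisfied by $v$ show that $x(z)\in M_\la(z)$ almost everywhere on the set $\varrho>0$. For any bounded invariant real Borel function $F$ we get
\begin{gather*}
(F\Psi,Xv)=\int_{\TT_\la}F\,(w_\la,Xx)\,\varrho\,dh,
\end{gather*}
that is, $F\Psi=\Psi[F\varrho x]$. Take for $F$ the indicator function of the set $\|\varrho x\|\leqslant N$ and let $N\to\infty$. Then $F\Psi\to\Psi$, and the space of wave packets is closed by Theorem~\ref{thm:norm}.
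\end{proof}

\subsection{Proof of the Main Theorem}

The convergence of~\eqref{form} was shown in Lemma~\ref{lem:growth}, and the dimension of $M_\la(z)$ was found in Section~\ref{subsec:fd}.

Let $y\in\Vc_\la$. By Corollary~\ref{cor:all}, the norm of $P_\la y$ is the supremum of $|(\Psi[x],y)|/\|\Psi[x]\|$. We compute it from~\eqref{packet} and~\eqref{norm}, and use~\eqref{sigmah}:
\begin{gather}\label{top}
\|P_\la y\|^2=\frac{q^{(\la,\la)-(\mu,\mu)}}{\chi_\La}\int_{\TT_\la}\|\wh y_\la(z)\|_{\HS}^2\,\frac{dh}{G(z,z)}
=\frac{\|\wh y_\la\|^2}{\chi_\La\,q^{(\mu,\mu)}}.
\end{gather}
The elements $\wh y_\la$ with $y\in\Vc_\la$ are dense in the subspace of weight $\la$ of $\Lc_\la$, because $\Psi[x]=0$ implies $x=0$. This subspace generates $\Lc_\la$, since $w_\la$ generates $W(\la;z)$ for all $z\in\TT_\la$.

The maps $y\mapsto P_\la y$ and $y\mapsto\wh y_\la$ are homomorphisms into unitary modules. So~\eqref{top} extends to all $y\in U\Vc_\la$, and it defines a unitary intertwiner $J_\la\colon\Hc_\la\to\Lc_\la$. Consider the homomorphism
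\begin{gather*}
\Vc\to\Lc_\la,\qquad y\mapsto J_\la P_\la y-\big(\chi_\La\,q^{(\mu,\mu)}\big)^{-1/2}\,\wh y_\la.
\end{gather*}
It vanishes in weight $\la$. Its image is therefore a submodule orthogonal to a generating subspace, and so it is zero. By~\eqref{decomp} and Theorem~\ref{thm:compl}, the sum of the operators $J_\la$ is the required unitary isomorphism. \qed

\subsection{Proof of Corollary~\ref{cor:planch}}

Apply the Main Theorem to the vector $Xv^\eta$:
\begin{gather}\label{finite}
\chi_{\La+\eta}\,q^{(\mu,\mu)}\|Xv^\eta\|^2=\sum_\la\int_{\TT_\la}\sum_x\|Xx\|^2\,d\sigma_\la,
\end{gather}
where $x$ runs over a basis of $M_\la(z)$ which is orthonormal for the form~\eqref{form} attached to the pair $(\La+\eta,\La'+\eta)$. As $\eta\to\infty$, the left hand side tends to $\chi\,q^{(\mu,\mu)}\|X\|_\mu^2$.

For fixed $\la$ and large $\eta$ we have $M_\la(z)=W(\la;z)_\mu$. By Lemma~\ref{lem:growth}, the sum of the terms with $\be_y\ne0$ in~\eqref{form} tends to zero uniformly on $\TT_\la$. So the term of~\eqref{finite} labelled by $\la$ tends to
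\begin{gather*}
\int_{\TT_\la}\big\|X|_{W(\la;z)_\mu}\big\|^2_{\HS}\,d\sigma_\la.
\end{gather*}
It never exceeds this limit, because $\langle x,x\rangle\geqslant\|x\|^2$. Together with Fatou's lemma, this allows us to pass to the limit in the sum. Taking $X=1$ gives~\eqref{theta}. \qed

\begin{Remark}
For $\g=\sll_2$ we have, in the usual notation for infinite products,
\begin{gather*}
g_{11}(u)=\frac{\big(q^2u;q^4\big)_\infty^2}{\big(u;q^4\big)_\infty\big(q^4u;q^4\big)_\infty},\qquad
\chi^{-1}=\big(q^2;q^4\big)_\infty^2\big(q^4;q^4\big)_\infty.
\end{gather*}
The constant and linear terms of~\eqref{theta} in $\operatorname{ch}W_1$ are then the classical identities of Gauss and Jacobi,
\begin{gather*}
\sum_{k\in\ZZ}(-1)^kq^{2k^2}=\big(q^2;q^4\big)_\infty^2\big(q^4;q^4\big)_\infty,\qquad
\sum_{k\geqslant0}(-1)^k(2k+1)\,q^{2k(k+1)}=\big(q^4;q^4\big)_\infty^3.
\end{gather*}
This gives an independent check of the constants in~\eqref{sigma}.
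\end{Remark}

\end{document}
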